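\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Fl}{\mathbf{F}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\dive}{div}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}
\title[Entire minimizers in a random metric]{Entire area minimizers of arbitrary codimension in a random metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider isotropic, conformally flat metrics on $\R^d$ that are generated by a Poisson process. For every $3\le k<d$ we prove that such a metric almost surely carries entire $k$-dimensional area minimizing cycles modulo $2$. They grow sublinearly away from planes whose directions form a dense set, and together they come within unit distance of a positive fraction of space. The codimension and the strength of the disorder are arbitrary.
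\end{abstract}

\maketitle

\section{Introduction}

The weighted area
\begin{equation}\label{eq:area}
\A(T)=\int_T a(x,\omega)\,d\mathcal H^k(x)
\end{equation}
of a $k$-dimensional surface $T\subset\R^d$ is the basic energy of extended objects in a disordered material, such as domain walls or flux sheets. Here $\omega$ is a random environment, and $\A$ is the area in the metric $a^{2/k}|dx|^2$. A nonempty surface without boundary is an \emph{entire minimizer} if no compactly supported modification lowers its area. For $k=1$ these are the bigeodesics of first passage percolation. For $k=d-1$ they correspond to the non-constant ground states of a random ferromagnet. Their existence is a long-standing question. Solving Plateau's problem in larger and larger balls need not produce one, since the solutions can be rough and leave every compact set.

We prove existence for all $3\le k<d$, for unoriented surfaces and isotropic weights generated by a Poisson process $\omega$. A typical example is
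\begin{equation}\label{eq:example}
a(x,\omega)=\min_{y\in\omega}\alpha(|x-y|^2),
\end{equation}
where $\alpha\ge1$ is smooth, nondecreasing, and constant on $[1/4,\infty)$.

The proof has two parts. We first move the surface and the Poisson points together by a volume preserving flow, which does not change the law of the environment. This shows that a Plateau solution typically stays within $R^\zeta$ of a plane on scale $R$, with $\zeta<1/2$. We then average over the direction of this plane. The surface selects its position using only the environment in a thin slab, and slabs in different directions have little in common. We deduce that a unit ball meets some minimizer of size $R$ with a probability that does not tend to zero as $R\to\infty$.

Section \ref{sec:back} reviews earlier work. Section \ref{sec:ass} contains the assumptions and Section \ref{sec:res} the statements. In Section \ref{sec:inner} we study the large-scale behavior of the area and of its first variation. Flatness is proved in Section \ref{sec:flat} and existence in Section \ref{sec:ex}. The last section describes the cases that remain open here.

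\section{Background}\label{sec:back}

\subsection{Periodic media}
In a periodic metric a large Plateau solution can be translated back to the origin, so that entire minimizers follow from compactness. Caffarelli and de la Llave \cite{CL01} proved much more for hypersurfaces: in every direction there is a minimizer at bounded distance from a plane. Their construction takes unions and intersections of sets, and has no counterpart in higher codimension.

\subsection{Random media}
Random surface energies homogenize under general assumptions, see \cite{CDSZ19} for hypersurfaces and \cite{LW10} for curves. This does not give entire minimizers, because a translation changes the environment. For $k=1$ the existence question goes back to Furstenberg \cite[(9.22)]{Ke86}. A recent preprint \cite{OA26} gives a negative answer for planar first passage percolation.

For the disordered ferromagnet on $\mathbb Z^d$, Wehr and Wasielak \cite{WW16} showed that non-constant ground states cannot be selected in a translation covariant way. Bassan, Gilboa and Peled \cite{BGP23} constructed non-constant ground states for $d\ge4$ and sufficiently concentrated couplings. In \cite[Section 9.5]{BGP23} they raise the problem in higher codimension, for the surfaces modulo $2$ of Ising gauge theory.

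Dembin, Elboim, Hadas and Peled \cite{DEHP24} consider graphs over $\mathbb Z^k$ of any codimension, with the Dirichlet energy in place of the area. They prove that the height is bounded for $k\ge5$ and unbounded for $k\le4$, with roughness exponent at most $1-k/4$. They also ask whether minimizers exist on the whole lattice.

In these works the route to an infinite surface is to localize it under fixed boundary conditions. Our argument does not use localization, and it covers the dimensions $k=3,4$, where \cite{DEHP24} suggests that localization fails. To our knowledge it gives the first existence result for the area functional in a random metric with $2\le k\le d-2$.

Several tools are taken from earlier work. Combining shifts of the environment with concentration is the method of \cite{DEHP24}, and shears of a Poisson process are used in \cite{BD24}. That the second order term of an inner variation is bounded by the area itself is classical \cite{Si83}, and is exploited for random flows in \cite{RW13}. Section \ref{sec:flat} uses Simon's scaling method \cite{Si97}, and \eqref{eq:clue} is a version of the small clue inequality of Galicza and Pete \cite{GP20}. The conclusion resembles Falconer's theorem \cite{Fa80} that a set containing a $k$-plane in every direction has positive measure if $k>d/2$.

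\section{Assumptions and flat chains}\label{sec:ass}

\subsection{Notation and assumptions}
Let $2\le k<d$ and $n=d-k$. We write $B_r(x)$ for an open ball, $B_r=B_r(0)$, and $[E]_h$ for the closed $h$-neighborhood of a set $E$. A \emph{plane} is an affine $k$-plane, and $G(k,d)$ is the set of planes through $0$. A \emph{dyadic cube} is a set $y+[0,\rho)^d$ with $\rho\in\{1,2,4,\dots\}$ and $y\in\rho\mathbb Z^d$. Constants $c,C>0$ may depend on the model and on fixed exponents.

Let $\omega$ be a homogeneous Poisson process on $\R^d$, and let $\F_U$ be generated by $\omega\cap U$. The weight is measurable and defined for all locally finite $\omega$. We assume that for some $\Lambda<\infty$ the following holds.
\begin{enumerate}
\item[(A1)] The function $a(x,\omega)\in[1,\Lambda]$ is continuous in $x$, depends on $\omega$ only through $\omega\cap B_1(x)$, and satisfies $a(gx,g\omega)=a(x,\omega)$ for all isometries $g$.
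\item[(A2)] There is a measurable field of symmetric matrices $\Sigma(x,\omega)$ with $|\Sigma|\le\Lambda$ such that, for every smooth diffeomorphism $\Phi$ with $|D\Phi-I|\le1/2$,
\begin{align*}
a(\Phi x,\Phi\omega)\le{}& a(x,\omega)+\Sigma(x,\omega):(D\Phi(x)-I)\\
&+\Lambda\sup_{B_2(x)}\big(|D\Phi-I|^2+|D^2\Phi|\big).
\end{align*}
\end{enumerate}
For \eqref{eq:example}, let $x+v$ be a nearest point of $\omega$. Keeping this point as a competitor in the minimum gives (A2) with $\Sigma=2\alpha'(|v|^2)v\otimes v$. Smooth examples arise by convolving \eqref{eq:example} with a radial mollifier $\eta$ supported in $B_{1/2}$. After a change of variables the additional first order terms involve only the symmetric matrices $\nabla\eta(v)\otimes v$ and $\eta(v)I$.

\subsection{Flat chains modulo $2$}
A $k$-chain $T$ of locally finite mass is identified with a rectifiable set, and addition is symmetric difference. We write $\|T\|$ for its area measure, $\M$ for mass, $\Fl$ for the flat norm, and $\pi_T$ for the projection onto the tangent space. We use the theorems on compactness, slicing, polyhedral approximation, deformation and constancy, and the isoperimetric inequality; see \cite{Fl66} and \cite[4.2.26]{Fe69}. In particular, if the masses of $T_j$ and $\partial T_j$ are locally bounded, a subsequence converges to some $T$, with
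\[
\Fl\big((T_j-T)\res B_r(x)\big)\to0\quad\text{for every $x$ and almost every $r$.}
\]

A chain is \emph{minimizing} in an open convex set $U$ if adding a cycle with compact support in $U$ does not lower its weighted area. It is a \emph{cycle in $U$} if it has no boundary there. For a compactly supported chain $S$ let
\[
m(S)=m(S,\omega)=\inf\{\A(S'):\partial S'=\partial S,\ \spt S'\text{ compact}\}.
\]
Directly from the definition,
\begin{equation}\label{eq:m}
m(S+S')\le m(S)+m(S'),\qquad |m(S)-m(S')|\le\Lambda\Fl(S-S').
\end{equation}
The upper bound in the next lemma relies on the finite coefficient group, compare \cite{Mo86}.

\begin{lemma}\label{lem:density}
Let $T$ be minimizing in $B_{2r}(x)$ for a weight with values in $[1,\Lambda]$. Then
\[
\|T\|(B_r(x))\le C\big(r^k+r\|\partial T\|(B_{2r}(x))\big).
\]
If $x\in\spt T$ and $T$ is a cycle in $B_r(x)$, then $\|T\|(B_r(x))\ge cr^k$.
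\end{lemma}

\begin{proof}
Assume $x=0$ and $r=1$. Put $\mu(s)=\|T\|(B_s)$ and $b=\|\partial T\|(B_2)$. For almost every $s$ the cycle $Z_s=\partial(T\res B_s)$ has mass at most $\mu'(s)+b$. Any filling $V$ of $Z_s$ can be projected into $\bar B_s$, so that $\mu(s)\le\Lambda\M(V)$. If $T$ has no boundary in $B_s$, the isoperimetric inequality gives $\mu\le C(\mu')^{k/(k-1)}$. This implies the lower bound.

For the upper bound, deform $Z_s$ onto a grid of mesh $\eps\le1$ and fill it with grid faces in a cube of bounded size. Each face is used at most once, hence
\[
\mu(s)\le C\big(\eps(\mu'(s)+b)+\eps^{-n}\big).
\]
If $\mu(1)\ge4C(1+b)$, the choice $\eps=(4C/\mu(s))^{1/n}$ gives $\mu'\ge c\mu^{1+1/n}$ on $(1,2)$. Integration yields $\mu(1)^{-1/n}\ge c$.
\end{proof}

The same proof applies to minimizers among chains confined to a large closed ball. Hence $m(S)$ is attained when $S$ is a disc or a simplex, and all minimizers lie within distance $C\M(S)^{1/k}$ of $\spt\partial S$. We also recall the standard closure property \cite[\S34]{Si83}. If continuous weights converge locally uniformly, minimizing cycles in $U$ subconverge to a minimizing cycle for the limit weight, and the supports converge locally in $U$.

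\section{Results}\label{sec:res}

Throughout we assume (A1) and (A2) and fix
\[
\max\{0,1-k/4\}<\zeta<1.
\]
An entire minimizer is a nonzero cycle that is minimizing in $\R^d$.

\begin{theorem}\label{thm:main}
Let $3\le k<d$. Then almost surely the following holds.
\begin{enumerate}
\item For a dense set of directions $\xi\in G(k,d)$ there is an entire minimizer $T$ with
\begin{equation}\label{eq:growth}
\sup_{x\in\spt T}\frac{\dist(x,\xi)}{(1+|x|)^\zeta}<\infty.
\end{equation}
\item The set of points within distance $1$ of such a minimizer has positive lower density in $\R^d$.
\end{enumerate}
\end{theorem}

For smooth weights, each $T$ is a smooth embedded minimal submanifold outside a closed set of dimension at most $k-2$ \cite{Fe70}.

The proof starts from Plateau's problem for the disc $D_N=(\R^k\times\{0\})\cap B_N$, where $N$ is a power of $2$. We need a consistent choice among its solutions. Let $\mathcal C_N$ be the compact set of chains with boundary $\partial D_N$, mass at most $\Lambda\M(D_N)$ and support in $\bar B_{CN}$. For large $C$ it contains all solutions. Fix a dense sequence $(S_i)$ in $\mathcal C_N$. From each nonempty closed subset we \emph{select} one element by minimizing first $\A$, then $\Fl(\cdot-S_1)$, then $\Fl(\cdot-S_2)$, and so on. This is a measurable function of the weight. Let $T_N$ be the element selected from $\mathcal C_N$. It is also selected from every closed subset that contains it.

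Set $Z_N=[\spt T_N]_1\cap B_{N/8}$ and
\[
\fl_T(x,r)=\inf_{P\text{ plane}}\ \sup\{\dist(y,P):y\in\spt T\cap B_r(x)\}.
\]
We omit the index when $T=T_N$.

\begin{proposition}\label{prop:flat}
Let $k\ge2$. There is $c_0>0$ with $\liminf_N N^{-k}\E|Z_N|\ge c_0$. For all sufficiently large $R$,
\[
\limsup_{N\to\infty}N^{-k}\,\E\big|\{x\in Z_N:\fl(x,R)>R^\zeta\}\big|\le R^{-1}.
\]
\end{proposition}

\section{Homogenization and inner variations}\label{sec:inner}

We begin with a counting estimate of lattice animal type \cite{CGGK93}. Call a subset of $B_N$ \emph{thin} if, for every dyadic $s\le N$, it meets at most $C_0(N/s)^k$ dyadic cubes of side $s$. By Lemma \ref{lem:density} we can fix $C_0$ such that $[\spt T_N\cap B_{N/2}]_1$ is always thin. The cubes met at one scale are children of those met at the scale above. Hence thin sets give rise to at most
\begin{equation}\label{eq:count}
\exp\big(C(N/s)^k\big)
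\end{equation}
different families of cubes of side $s$.

\begin{lemma}\label{lem:animal}
Let a random set of dyadic cubes of side $\rho\le N$ be marked. Assume that every finite family $Y$ is completely marked with probability at most $q^{|Y|}$, where $q\le1$. Then the maximal number of marked cubes met by a thin set has expectation at most $Cq^{k/d}(N/\rho)^k$.
\end{lemma}

\begin{proof}
If $q(N/\rho)^d\le1$, count all marked cubes meeting $B_N$. Otherwise choose a dyadic $s\in[\rho,N]$ comparable to $\rho q^{-1/d}$. Each family in \eqref{eq:count} contains at most $C(N/s)^k/q$ cubes of side $\rho$. If $X$ of them are marked, expanding a product gives
\[
\E2^X\le(1+q)^{C(N/s)^k/q}\le\exp\big(C(N/s)^k\big).
\]
Sum over the families and apply Jensen's inequality.
\end{proof}

We use Talagrand's inequality \cite{Ta95} in the form \cite[Corollary 4.7]{Le01}. Let $F$ be a function of independent variables $\omega_i$. Suppose that for every $\omega$ there are $c_i\ge0$ with $\sum c_i^2\le V$ and $F(\omega')\le F(\omega)+\sum c_i1_{\omega_i\ne\omega_i'}$ for all $\omega'$. Then
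\begin{equation}\label{eq:tal}
\Prob(|F-\operatorname{med}F|\ge t)\le4e^{-t^2/(4V)}.
\end{equation}
For $F=m(S,\omega)$ we take as variables the restrictions of $\omega$ to unit cubes $K$. We may choose $c_K=\Lambda\|T\|([K]_1)$, where $T$ is a minimizer for $\omega$. For discs and simplices $S$ these numbers are bounded, by Lemma \ref{lem:density}.

Let $\tau\ge1$ be the infimum of $\E m(K)/\M(K)$ over all $k$-dimensional cubes $K$. For every $k$-simplex $\Delta$,
\begin{equation}\label{eq:tau}
\rho^{-k}\E m(\rho\Delta)\to\tau\M(\Delta)\quad\text{as }\rho\to\infty.
\end{equation}
The upper bound follows from \eqref{eq:m} and isotropy by tiling. The lower bound follows by tiling the complement of $\rho\Delta$ in a coplanar cube.

Enumerate the pairs $(\Delta_i,G_i)$ in which $\Delta_i$ is a simplex with rational vertices and $G_i$ is the exponential of a rational trace-free matrix. A dyadic cube $Q=y+[0,\rho)^d$ \emph{satisfies} (H) if
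\begin{equation}
\big|\rho^{-k}m\big(\rho\Delta_i,G_i(\omega-y)\big)-\tau\M(\Delta_i)\big|\le1/i(\rho)\quad\text{for all }i\le i(\rho).\tag{H}
\end{equation}
Note that $G_i(\omega-y)$ has the law of $\omega$. By \eqref{eq:tau} and \eqref{eq:tal} with $V=C_i\rho^k$, we can let $i(\rho)\to\infty$ so slowly that, for large $\rho$, the condition fails with probability at most $e^{-\rho}$ and depends only on $\omega\cap B_{\rho\log\rho}(y)$.

The second condition concerns the \emph{stress} of $T_N$, the bounded symmetric matrix field
\[
\Theta=a\,\pi_{T_N}+\Sigma.
\]
Fix $\sigma$ with $\max\{0,1-k/4\}<\sigma<\zeta$. Put $\kappa=k-4+4\sigma>0$, and fix an integer $p\ge2$ with $d/(p-1)<\kappa$. Let $\mathcal X_Q$ consist of the smooth divergence-free fields $X$ supported in $B_{2d\rho}(y)\cap B_{N/2}$ with $|D^iX|\le\rho^{1-i}$ for $0\le i\le p$. The cube \emph{satisfies} (S) if
\begin{equation}
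\Big|\int\Theta:DX\,d\|T_N\|\Big|\le\rho^{k-1+\sigma}\quad\text{for all }X\in\mathcal X_Q.\tag{S}
\end{equation}
It is \emph{good} if it satisfies both conditions, and \emph{bad} otherwise.

\begin{proposition}\label{prop:good}
There is $\gamma>0$ such that for all large $\rho$, all $N$, and every finite family $Y$ of dyadic cubes of side $\rho$,
\[
\Prob(\text{all cubes of $Y$ are bad})\le\exp(-\rho^\gamma|Y|).
\]
\end{proposition}

\begin{proof}
One of the two conditions must fail on at least half of $Y$. At the cost of a factor $2^{|Y|+1}$ we may therefore treat them separately. For (H), choose $c|Y|/(\log\rho)^d$ cubes whose conditions are independent.

For (S), choose $Y'\subset Y$ with $|Y'|\ge c|Y|$ such that the balls $B_{2d\rho}(y)$ are disjoint, and let $W$ be their union. By the entropy bound for balls in $C^p$, each $\mathcal X_Q$ has a symmetric net of accuracy $1/\rho$ for $\sup|DX|$ with at most $\exp(C\rho^{d/(p-1)})$ elements. If (S) fails for $Q$ and $\rho$ is large, some element $X_Q$ of the net satisfies
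\begin{equation}\label{eq:neg}
\int\Theta:DX_Q\,d\|T_N\|\le-\tfrac12\rho^{k-1+\sigma}.
\end{equation}

Fix one element $X_Q$ for each $Q\in Y'$, and let $\Phi$ be the flow of $X=\sum X_Q$ at a small time $t>0$. Then
\[
|D\Phi-I-tDX|\le Ct^2,\qquad|D^2\Phi|\le Ct/\rho.
\]
The tangential Jacobian of $\Phi$ is $1+t\,\pi_{T_N}:DX+O(t^2)$. Since $\Phi$ fixes $\partial D_N$, the chain $\Phi_\#T_N$ is a competitor in the environment $\Phi\omega$. Assumption (A2) and Lemma \ref{lem:density} give
\[
m(D_N,\Phi\omega)\le m(D_N,\omega)+t\int\Theta:DX\,d\|T_N\|+C|Y'|\rho^k(t^2+t/\rho).
\]
Take $t=c_1\rho^{\sigma-1}$ with $c_1$ small. If \eqref{eq:neg} holds for all $Q\in Y'$, then
\begin{equation}\label{eq:drop}
m(D_N,\Phi\omega)\le m(D_N,\omega)-c|Y'|\rho^{k-2+2\sigma}.
\end{equation}

The map $\Phi$ preserves volume and is the identity outside $W$. Given $\omega\setminus W$, the two minima therefore have the same law. We apply \eqref{eq:tal} conditionally, with $V=C|Y'|\rho^k$, and find that \eqref{eq:drop} has probability at most $8\exp(-c|Y'|\rho^\kappa)$. Since $d/(p-1)<\kappa$, we can sum over all choices of the fields $X_Q$.
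\end{proof}

Condition (H) determines the large-scale limit of both the surface and its stress. The relation \eqref{eq:stress} is of the kind introduced by Kirkwood and Buff \cite{KB49}.

\begin{lemma}\label{lem:blow}
Let $\omega_j$, $N_j$, $x_j$ and $\rho_j\to\infty$ be such that $x_j$ lies in a cube satisfying (H) with side in $[\rho_j,2\rho_j)$. Let $T_j$ and $\Theta_j$ be the chain $T_{N_j}$ and its stress in the variable $(x-x_j)/\rho_j$. Then a subsequence of $T_j$ converges to a chain $T$ that minimizes Euclidean area, and
\begin{equation}\label{eq:stress}
(\Theta_j:A)\,\|T_j\|\rightharpoonup\tau\,(\pi_T:A)\,\|T\|\quad\text{for every trace-free }A.
\end{equation}
The supports converge locally in every open set in which the $T_j$ are cycles.
\end{lemma}

\begin{proof}
We may assume that $x_j$ and $\rho_j$ are the corner and the side of the cube, since the similarities relating the two rescalings subconverge. Lemma \ref{lem:density} provides a limit $T$. Write $a_j,m_j$ for the rescaled weight and minimum, and pass to a subsequence with $a_j\|T_j\|\rightharpoonup\mu$.

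By (H), \eqref{eq:m} and polyhedral approximation,
\begin{equation}\label{eq:upper}
\limsup m_j(S)\le\tau\M(S)
\end{equation}
for every compactly supported $S$. For a flat disc $D$ we even have $m_j(D)\to\tau\M(D)$, by applying \eqref{eq:upper} to the complement of $D$ in a coplanar simplex.

For the lower bound we use the blow-up method \cite{FM92}. At $\|T\|$-almost every $x$, the tangent disc $D$ of radius $r$ satisfies $\Fl(T\res B_r(x)-D)=o(r^k)$. For almost every $r$,
\[
\mu(\bar B_r(x))\ge\limsup m_j(T_j\res B_r(x))\ge\tau\M(D)-o(r^k).
\]
Differentiation gives
\begin{equation}\label{eq:lower}
\mu\ge\tau\|T\|.
\end{equation}
This step did not use minimality.

Now let $\partial S=\partial(T\res B_r)$. For almost every $r$, minimality of $T_j$, \eqref{eq:m} and \eqref{eq:upper} yield
\[
\tau\|T\|(B_r)\le\mu(B_r)\le\liminf m_j(T_j\res B_r)=\liminf m_j(S)\le\tau\M(S).
\]
So $T$ is minimizing and $\mu=\tau\|T\|$. The lower density bound gives the convergence of supports.

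Finally let $A$ be rational and trace-free, let $t$ be small and rational, and put $G=e^{tA}$. By (H), the proof of \eqref{eq:lower} also applies to $G_\#T_j$ with the weights generated by $G(\omega_j-x_j)$. We bound these weights by (A2) and expand the Jacobian. For $0\le\varphi\in C_c(\R^d)$ this gives
\[
\tau\int\varphi\,(1+t\,\pi_T:A)\,d\|T\|\le\liminf\int\varphi\,(a_j+t\,\Theta_j:A)\,d\|T_j\|+C_{\varphi,A}t^2.
\]
The terms of order zero cancel. Letting $t\to0$ with both signs proves \eqref{eq:stress}.
\end{proof}

\section{Flatness}\label{sec:flat}

We first propagate qualitative flatness to smaller scales.

\begin{lemma}\label{lem:decay}
There are $\eps_0>0$, a power $\theta<1$ of $2$, and a nonincreasing function $\eta(\rho)\to0$ with the following property. Let $x\in\spt T_N\cap B_{N/2}$ lie in a good cube of side $\rho\le N/4$, and let $\fl(x,\rho)\le\eps_0\rho$. Then
\[
\frac{\fl(x,\theta\rho)}{\theta\rho}\le\frac12\,\frac{\fl(x,\rho)}{\rho}+\eta(\rho).
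\]
\end{lemma}

\begin{proof}
Let $T$ be a Euclidean minimizing cycle in $B_2$ with $0\in\spt T$ and $\eps=\fl_T(0,1)\le\eps_0$. Choose $s\in(1/2,1)$ with a slice of bounded mass. Comparison with the projection onto the optimal plane shows that the mass ratio in $B_s$ is at most $1+C\eps$. By Allard's theorem \cite[Theorem 24.2]{Si83}, in a ball of fixed radius $T$ is a $C^{1,\alpha}$ graph of small slope. The graph solves the minimal surface system and has height at most $C\eps$, so Schauder estimates bound its second derivatives by $C\eps$. Hence
\[
\fl_T(0,2\theta)\le C\theta^2\eps\le\theta\eps/2
\]
for small $\theta$. If no function $\eta$ existed, Lemma \ref{lem:blow} would produce a limit violating this inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
\emph{Step 1: the largest scale.} The cube $[0,N)^d$ satisfies (H) with probability tending to one. Since $|Z_N|\le CN^k$, we may restrict to this event. By the convex hull property and constancy, $D_1$ is the only Euclidean minimizer with boundary $\partial D_1$. Lemma \ref{lem:blow} therefore shows that $\fl(0,N/2)=o(N)$ uniformly, and that $\spt T_N$ meets $B_{N/32}$ for large $N$. Lemma \ref{lem:density} then gives $|Z_N|\ge cN^k$, which proves the first claim.

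\emph{Step 2: regular points.} Fix $M$ with $\sigma+6/M<\zeta$, and put $L=R^6$ and $r=L^{1/M}$. Call $x\in\spt T_N\cap B_{N/4}$ \emph{regular} if no bad cube of side $\rho\in[r,N]$ that meets $\spt T_N\cap B_{N/2}$ lies within distance $\rho^M$ of $x$. By Lemma \ref{lem:animal} and Proposition \ref{prop:good}, the unit neighborhood of the other points has expected volume at most
\[
CN^k\sum_{\rho\ge r\text{ dyadic}}\rho^{Md}e^{-\rho^\gamma k/d}\le R^{-1}N^k
\]
for large $R$. It remains to show that, for $R$ and then $N$ large, every regular point satisfies
\begin{equation}\label{eq:goal}
\fl(x,R+1)\le CrR^\sigma.
\end{equation}

Iterating Lemma \ref{lem:decay} at $x$ from scale $N/4$ gives $\fl(x,L)\le\eps_0L/4$. We can then restart the iteration at any $y\in\spt T_N\cap B_{L/2}(x)$, and obtain
\begin{equation}\label{eq:qual}
\fl(y,\rho)\le C\rho\big((\rho/L)^c+\eta(\rho)\big)\qquad\text{for }r\le\rho\le L/2.
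\end{equation}
Define
\[
w(y,\rho)=e^{|y-x|L^{-3/4}}\big(r\rho^\sigma+L^{-1/4}\rho^{3/2}\big),\qquad
\lambda=\sup\frac{\fl(y,\rho)}{w(y,\rho)},
\]
where the supremum is over these $y$ and all $0<\rho\le L/2$. It is finite, because $\fl(y,\rho)\le\rho$. A uniform bound on $\lambda$ implies \eqref{eq:goal}.

\emph{Step 3: blow-up.} Suppose that $\lambda_j\to\infty$ along a sequence of data $(\omega,N,R,x)$. Choose $(y_j,\rho_j)$ at which the ratio is at least $\lambda_j/2$. From $\rho_j\ge\lambda_jw(y_j,\rho_j)/2$ we get, for large $j$,
\[
\rho_j/r\to\infty,\qquad\rho_j\le L^{1/2},\qquad|y_j-x|\le L^{3/4}\log L.
\]
Put $\eps_j=\fl(y_j,\rho_j)/\rho_j$. By \eqref{eq:qual} and the choice of $(y_j,\rho_j)$,
\begin{equation}\label{eq:eps}
\eps_j\to0,\qquad\rho_j^{\sigma-1}/\eps_j\to0.
\end{equation}
Rescale $B_{\rho_j}(y_j)$ to $B_1$ and call the resulting chains $T_j$. For fixed $K$ and large $j$, the near maximality of the ratio gives
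\begin{equation}\label{eq:holder}
\fl_{T_j}(y,s)\le C\eps_j(s^\sigma+s^{3/2})\quad\text{for }y\in\spt T_j\cap B_K,\ 0<s\le K,
\end{equation}
with $C$ independent of $K$.

After rotations, which we may assume to converge, we have coordinates $(x',z)\in\R^k\times\R^n$ with $|z|\le2\eps_j$ on $\spt T_j\cap B_1$. By Lemma \ref{lem:blow}, \eqref{eq:holder} and constancy, the chains $T_j$ and their supports converge to $\R^k\times\{0\}$. For fixed $s$ the optimal planes in \eqref{eq:holder} thus become horizontal. Hence there are affine functions $l_j$ with
\begin{equation}\label{eq:affine}
|z/\eps_j-l_j(x')|\le C(s^\sigma+s^{3/2})\quad\text{on }\spt T_j\cap B_s(y).
\end{equation}

Take first $y=0$ and $s\ge1$. The bound in $B_1$ shows that the $l_j$ are bounded, so $z/\eps_j$ is locally bounded on $\spt T_j$. Along a subsequence and for $K_j\to\infty$ slowly, the sets
\[
\{(x',z/\eps_j):(x',z)\in\spt T_j\cap B_{K_j}\}
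\]
converge locally to a closed set that projects onto $\R^k$. By \eqref{eq:affine} with small $s$, its fibers are single points. It is therefore the graph of a continuous function $u:\R^k\to\R^n$, and
\begin{equation}\label{eq:unif}
z/\eps_j-u(x')\to0\quad\text{locally uniformly on }\spt T_j.
\end{equation}
On a ball of radius $s\ge1$ about the origin, $u$ is within $Cs^{3/2}$ of an affine function.

\emph{Step 4: the limit equation.} We test (S) with an infinitesimal bending of the plane. Let $V\in C_c^\infty(\R^k,\R^k)$ and $\phi=\dive V$. Let $\chi\in C_c^\infty(\R^n)$ equal $1$ near $0$, and let $e_i$ be the direction of $z_i$. Set
\[
\Psi=\chi(z)\big(V+\tfrac12z_i^2\nabla\phi\big),\qquad
X=\big(-\partial_{z_i}\Psi,\ (\dive_{x'}\Psi)\,e_i\big).
\]
The field $X$ is divergence-free and compactly supported. Near $z=0$ the symmetric part of $DX$ equals
\[
z_iA(x')+O(|z|^2),\qquad A=-D^2\phi+\Delta\phi\;e_i\otimes e_i,
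\]
and $A$ is trace-free.

If $X$ is supported in $B_K$ with $K\ge1$, apply (S) in the cube containing $y_j$ with side in $[K\rho_j,2K\rho_j)$. This cube is good because $x$ is regular. We obtain
\[
\Big|\int\Theta_j:DX\,d\|T_j\|\Big|\le C_X\rho_j^{\sigma-1}.
\]
Divide by $\eps_j$. Since $\Theta_j$ is bounded and symmetric, \eqref{eq:eps}, \eqref{eq:unif} and \eqref{eq:stress} give
\[
0=\lim\int u_i\,\Theta_j:A\,d\|T_j\|=-\tau\int_{\R^k}u_i\,\Delta\dive V\,dx'.
\]
So $\Delta u$ is constant and $D^2u$ is harmonic. The mean value property and the growth bound give $|D^2u(x')|\le Cs^{-1/2}$ for all large $s$. Hence $u$ is affine. By \eqref{eq:unif} this means $\fl_{T_j}(0,1)=o(\eps_j)$, contradicting the definition of $\eps_j$.
\end{proof}

\section{Existence}\label{sec:ex}

From now on $k\ge3$, so that Proposition \ref{prop:flat} also holds with exponent $3/10$. For a bounded function $f$ of the environment, define its average along the surface by
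\[
\langle f\rangle_N=N^{-k}\,\E\int_{Z_N}f(\omega-x)\,dx.
\]
Conditional expectations are always defined by integrating out the remaining Poisson points. The next estimate says that a rotation invariant function barely notices if the distant part of the environment is resampled.

\begin{proposition}\label{prop:resample}
Let $R$ be large and $r=R^{9/10}$. Let $f$ be rotation invariant and $\F_{B_R}$-measurable, with $0\le f\le1$. Then
\[
\limsup_{N\to\infty}\big\langle f-\E[f\,|\,\F_{B_r}]\big\rangle_N\le CR^{-9/100}.
\]
\end{proposition}

\begin{proof}
Choose a dyadic $\ell\in[R^{6/5},2R^{6/5})$ and put $h=(3d\ell)^{3/10}+1\le CR^{9/25}$. For $\xi\in G(k,d)$ let
\[
g=f-\E[f\,|\,\F_{B_r}],\qquad U_\xi=B_R\cap[\xi]_{3h},\qquad v_\xi=\E[g\,|\,\F_{U_\xi}].
\]

\emph{Step 1: one slab reveals little about $g$.} We claim that
\begin{equation}\label{eq:clue}
\E v_\xi^2\le C(h/r)^n.
\end{equation}
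Let $g_i$ be the kernels in the chaos expansion of $g$ \cite[Chapter 18]{LP18}. Conditioning on $\F_U$ multiplies the $i$-th kernel by $1_{U^i}$. Thus $g_i$ vanishes on $(B_r)^i$, and
\[
\E v_\xi^2=\sum_{i\ge1}i!\,\big\|g_i1_{(U_\xi)^i}\big\|_{L^2}^2.
\]
By rotation invariance the left side does not depend on $\xi$. Average over a uniformly distributed $\xi$. Every tuple that contributes contains a point $y$ with $|y|\ge r$, and $y\in U_\xi$ has probability at most $C(h/r)^n$. Since $\E g^2\le1$, this proves \eqref{eq:clue}.

\emph{Step 2: a coarse description of the surface.} For a dyadic cube $Q$ of side $\ell$, let $3Q$ be the open concentric cube of triple size. Fix a set of at most $R^C$ planes that approximates, to within distance $1$ on $5Q$, every plane meeting $5Q$. Call $Q$ \emph{flat} if
\[
\spt T_N\cap3Q\subset[P_Q]_h
\]
for a plane $P_Q$ of this set. By Proposition \ref{prop:flat} at radius $3d\ell$, the part of $Z_N$ outside flat cubes contributes at most $\ell^{-1}+o(1)$ to $\langle g\rangle_N$.

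A \emph{pattern} $\Pi$ is a subfamily of the cubes of side $\ell$ met by a thin set, together with a choice of $P_Q$ for each of its cubes. The flat cubes meeting $Z_N$, with their planes, form the \emph{actual} pattern. By \eqref{eq:count} the number of patterns is at most
\begin{equation}\label{eq:patterns}
\exp\big(C(N/\ell)^k\log R\big).
\end{equation}

\emph{Step 3: a fixed pattern.} Fix $\Pi$ and put
\[
W=\bigcup_{Q\in\Pi}\big(3Q\setminus[P_Q]_h\big),\qquad W^-=\{y:B_1(y)\subset W\}.
\]
Let $T_\Pi$ be selected from the closed set $\{T\in\mathcal C_N:\spt T\cap W=\emptyset\}$. We discard $\Pi$ if this set is empty. By (A1), $T_\Pi$ depends only on $\omega\setminus W^-$. Let $Z_\Pi=[\spt T_\Pi]_1\cap B_{N/8}$.

Let $Q\in\Pi$, and write $\xi$ for the direction of $P_Q$. Every $x\in Q\cap Z_\Pi$ lies in $[P_Q]_{h+1}$. For large $R$ and all $x\in Q\cap[P_Q]_{h+1}$ we have $x+(B_R\setminus U_\xi)\subset W^-$, and therefore
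\begin{equation}\label{eq:centered}
\E\big[(g-v_\xi)(\omega-x)\,\big|\,\omega\setminus W^-\big]=0.
\end{equation}

Subdivide each $Q\in\Pi$ into dyadic cubes $K$ with side in $[R,2R)$, and keep those meeting $[P_Q]_{h+1}$. In total there are at most $C(N/R)^k$ of them. By Lemma \ref{lem:density} there is $C_1$ such that always $|Z_N\cap K|\le C_1R^k$. Define
\begin{align*}
Y_K&=1_{\{|Z_\Pi\cap K|\le C_1R^k\}}\int_{Z_\Pi\cap K}(g-v_\xi)(\omega-x)\,dx,\\
Y_K'&=\min\Big\{C_1R^k,\ \int_{K\cap[P_Q]_{h+1}}v_\xi(\omega-x)^2\,dx\Big\}.
\end{align*}
Both are bounded by $CR^k$, and \eqref{eq:clue} gives
\[
\E Y_K'\le CR^k(h^2/r)^n\le CR^{k-9/50}.
\]

Split the cubes $K$ into boundedly many classes, with mutual distances greater than $2R$ in each class. Within a class the $Y_K'$ are independent. Conditionally on $\omega\setminus W^-$ the $Y_K$ are independent as well, and they are centered by \eqref{eq:centered}. The inequalities of Hoeffding and H\"older give, for all real $t$,
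\begin{equation}\label{eq:hoeff}
\E\,e^{t\sum Y_K}\le e^{Ct^2R^kN^k},\qquad
\E\,e^{t\sum(Y_K'-\E Y_K')}\le e^{Ct^2R^kN^k}.
\end{equation}

\emph{Step 4: the actual pattern.} By \eqref{eq:patterns} and \eqref{eq:hoeff}, the maximum over all patterns of either centered sum has expectation at most
\[
CN^k\big((R/\ell)^k\log R\big)^{1/2}\le CN^kR^{-1/4}.
\]
For the actual pattern, $T_N$ avoids $W$, so the selection rule gives $T_\Pi=T_N$. Hence the integral of $g-v_\xi$ over the flat part of $Z_N$ equals $\sum Y_K$. Since $|v_\xi|\le1$, the integral of $v_\xi^2$ over this set is at most $\sum Y_K'$. The Cauchy--Schwarz inequality and $|Z_N|\le CN^k$ now yield
\[
\limsup_{N\to\infty}\langle g\rangle_N\le\ell^{-1}+CR^{-1/4}+C\big(R^{-9/50}+R^{-1/4}\big)^{1/2}.
\]
This is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $R_0$ be large and $R_{j+1}=R_j^{10/9}$. Let $A_J$ be the event that there is a minimizing cycle $T$ in $B_{R_J-1}$ whose support meets $\bar B_1$ and which satisfies
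\begin{equation}\label{eq:allscales}
\fl_T(0,R)\le R^\zeta\quad\text{for all }R=2^iR_0\le R_J-1,\ i\ge0.
\end{equation}
By the closure property this is a closed condition on the weight. The events $A_J$ are decreasing, rotation invariant and $\F_{B_{R_J}}$-measurable.

For large $N$ and $x\in Z_N$, the translate $T_N-x$ shows that $\omega-x\in A_J$, unless one of the flatness conditions fails. Proposition \ref{prop:flat} gives
\[
\liminf_N\langle1_{A_J}\rangle_N\ge c_0-2/R_0.
\]
Apply Proposition \ref{prop:resample} to $f_j=\Prob(A_J\,|\,\F_{B_{R_j}})$ for $j=J,\dots,1$. Then
\[
\liminf_N\langle f_0\rangle_N\ge c_0-2/R_0-C\sum_{j\ge1}R_j^{-9/100}\ge c_0/2,
\]
where we fix $R_0$ large and independent of $J$.

Let $p_J=\Prob(A_J)=\E f_0$. Mark a unit cube $K$ if $\int_Kf_0(\omega-x)\,dx>\sqrt{p_J}$. This has probability at most $\sqrt{p_J}$, and cubes at distance greater than $2R_0$ are marked independently. So Lemma \ref{lem:animal} applies with $q=p_J^{\beta}$, where $\beta>0$ depends only on $R_0$ and $d$. It gives
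\[
c_0/2\le C\sqrt{p_J}+Cp_J^{\beta k/d}.
\]
Hence $p_J$ is bounded below, and $A_\infty=\bigcap_JA_J$ has positive probability. On $A_\infty$, the closure property provides an entire minimizer $T$ that meets $\bar B_1$ and satisfies \eqref{eq:allscales} for all $i$.

We next verify \eqref{eq:growth} for this $T$. By Lemma \ref{lem:density}, the part of $T\res B_R$ within distance $\delta R$ of a $(k-1)$-plane has mass at most $C\delta R^k$, while the total mass is at least $cR^k$. So $\spt T\cap B_R$ contains $k+1$ points, each at distance at least $cR$ from the affine span of the preceding ones. It follows that the optimal planes at radii $R=2^iR_0$ and $2R$ differ in direction by at most $CR^{\zeta-1}$. Their directions converge at this rate to some $\xi$, which proves \eqref{eq:growth}.

By the ergodic theorem, the set $\{x:\omega-x\in A_\infty\}$ almost surely has density $\Prob(A_\infty)>0$. This is assertion (2).

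For a closed ball $O\subset G(k,d)$, consider the event that some entire minimizer satisfies \eqref{eq:growth} with $\xi\in O$. It is a countable union of closed conditions on the weight, and it is translation invariant. Its probability is positive, because finitely many rotations of $O$ cover $G(k,d)$. By ergodicity the probability is one. A countable base of such balls gives assertion (1).
\end{proof}

\section{The remaining cases}

The assumption $k\ge3$ enters only in Proposition \ref{prop:resample}. A surface in a slab of thickness $h$ can choose among about $h^n$ positions, whereas the slab reveals a fraction $(h/r)^n$ of the variance of $g$. We need the product to be small, that is, a roughness exponent below $1/2$. For $k=2$, Proposition \ref{prop:flat} gives every exponent above $1/2$. This case is borderline for our argument, and we do not settle it.

We also do not treat oriented surfaces. The upper bound in Lemma \ref{lem:density} fails for integer multiplicities, and both the concentration estimates and the counting of thin sets depend on it.

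\end{document}
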